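\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Unique continuation for quasi-linear NLS]{Unique continuation for quasi-linear Schr\"odinger equations under the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unique continuation for smooth solutions of quasi-linear Schr\"odinger equations on closed manifolds, from any open set which satisfies the geometric control condition for the metric defined by the solution. The solution may be large, and the nonlinearity need only be of Gevrey class $2$. This exponent is optimal: for every $\sigma>2$, the property fails under the same geometric condition for a linear equation with a time dependent potential of Gevrey class $\sigma$.
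\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with unique continuation for the quasi-linear system
\begin{equation}\label{NLS}
\partial_tu=\sum_{a,b}A^{ab}(t,x,u,Xu)\,X_aX_bu+F(t,x,u,Xu),\qquad (t,x)\in I\times M .
\end{equation}
Here $I$ is an open interval, $M$ is a smooth closed connected manifold of dimension $d\geq1$, and $u$ takes values in $\R^N$. The $X_a$ are finitely many smooth vector fields which span every tangent space, and $Xu=(X_au)_a$. On $\T^d=(\R/2\pi\mathbb Z)^d$ one can take $X_a=\partial_{x_a}$. The real matrices $A^{ab}$ and the vector $F$ are defined for all values of $z=(u,Xu)$. Two definitions enter the statements.

\begin{definition}
Let $\Omega\subset M$ be open. A smooth function $u$ belongs to $G^\sigma(I\times\Omega)$ if, for every compact $K\subset I\times\Omega$ and every differential operator $D$ on $M$, there is $C>0$ such that
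\[
\sup_K|D\partial_t^nu|\leq C^{n+1}n!^{\sigma},\qquad n\geq0 .
\]
A smooth function of $(t,x,z)$ is of class $G^2$ if the same bounds hold, with $\sigma=2$, for all its derivatives of order $n$ in the variables $(t,z)$.
\end{definition}

\begin{definition}\label{gcc}
The system \eqref{NLS} is of \emph{Schr\"odinger type along} a smooth solution $u$ if
\[
A^{ab}\big(t,x,u(t,x),Xu(t,x)\big)=g^{ab}(t,x)\,J(t,x),
\]
where $J$ is a smooth real matrix with $J^2=-\mathrm{Id}$, the $g^{ab}$ are smooth real functions, and
\[
p_t(x,\xi):=\sum_{a,b}g^{ab}(t,x)\,\xi(X_a)\,\xi(X_b)>0\qquad\text{for }\xi\in T_x^*M\setminus\{0\}.
\]
An open set $\omega\subset M$ satisfies the \emph{geometric control condition} for $p_t$ if every geodesic of this metric, with $t$ held fixed, meets $\omega$ at some positive value of its parameter.
\end{definition}

\noindent Throughout the paper $A^{ab}$ and $F$ are of class $G^2$. This includes polynomial and analytic nonlinearities, and it allows cut-off functions. We can now state our main theorem.

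\begin{theorem}{\bf (Unique Continuation).}\label{main}
Let $u\in C^\infty(I\times M)$ be a solution of \eqref{NLS} along which the system is of Schr\"odinger type. Suppose that $\omega$ satisfies the geometric control condition for $p_{t_0}$, for some $t_0\in I$. Then there is an open interval $I_1\ni t_0$ with the following properties.
\begin{enumerate}
\item If $\tilde u\in G^2(I\times M)$ solves \eqref{NLS} and $u=\tilde u$ on $I\times\omega$, then $u=\tilde u$ on $I_1\times M$.
\item If $A^{ab}$ and $F$ do not depend on $t$ and $\partial_tu=0$ on $I\times\omega$, then $\partial_tu=0$ on $I_1\times M$.
\end{enumerate}
In particular, if the geometric control condition holds at all times, these conclusions hold on $I\times M$.
\end{theorem}

Neither smallness nor a Hamiltonian structure is assumed. The function $\tilde u$ may be any smooth stationary solution or standing wave. We single out three cases.

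\begin{corollary}\label{examples}
Let $u$ be smooth on $I\times M$.
\begin{enumerate}
\item Let $M=\T^d$, let $h_1,h_2$ be real polynomials, and suppose that
\begin{equation}\label{QNLS}
\ii\partial_tu+\Delta u+h_1'(|u|^2)\Delta\big(h_1(|u|^2)\big)u+h_2(|u|^2)u=0 .
\end{equation}
If $u=0$ on $I\times\omega$ and, at one time, $\omega$ satisfies the geometric control condition for $(1+2|u|^2h_1'(|u|^2)^2)^{1/2}|\xi|^2$, then $u\equiv0$.
\end{enumerate}
In the next two cases $M$ is Riemannian and $\omega$ satisfies the geometric control condition for its metric.
\begin{enumerate}\setcounter{enumi}{1}
\item Suppose that $\ii\partial_tu+\Delta u=F(t,x,u,Xu)$, with $F$ of class $G^2$ and $F(t,x,0,0)=0$. If $u=0$ on $I\times\omega$, then $u\equiv0$.
\item Suppose that $u:I\times M\to\mathbb S^2$ is a Schr\"odinger map, that is, $\partial_tu=u\times\Delta u$. If $\partial_tu=0$ on $I\times\omega$, then $u$ is a time independent harmonic map.
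\end{enumerate}
\end{corollary}

The exponent $2$ cannot be increased, even for linear equations.

\begin{theorem}{\bf (Optimality).}\label{sharp}
There is an open set $\omega\subset\T^2$, satisfying the geometric control condition for the flat metric, with the following property. For every $\sigma>2$ there are complex valued functions $V\in G^\sigma(\R\times\T^2)$ and $u\in C^\infty(\R\times\T^2)$, $2\pi$-periodic in time, such that
\[
\ii\partial_tu+\Delta u+Vu=0,\qquad u=0\ \text{ on }\R\times\omega,\qquad u(t,\cdot)\not\equiv0\ \text{ for all }t .
\]
\end{theorem}

The problem comes from control theory. Lebeau \cite{Lebeau} proved that the geometric control condition implies observability of the linear Schr\"odinger equation in any time. To control and stabilize large solutions of semi-linear equations, Dehman-G\'erard-Lebeau \cite{DGL} assumed in addition a unique continuation property for equations with smooth time dependent potentials. This raised the question of whether the first assumption makes the second one superfluous; see the survey by Laurent \cite{Laurent}. Theorems \ref{main} and \ref{sharp} answer it in the Gevrey scale: it does up to the class $G^2$, also for quasi-linear equations, and it does not in any larger class.

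We recall the closest results. For linear equations with coefficients analytic in time, unique continuation holds from every open set, by the theorems of Tataru \cite{Tataru}, Robbiano-Zuily \cite{RZ} and H\"ormander \cite{Hor97}. Filippas-Laurent-L\'eautaud \cite{FLL} extended this to lower order terms of class $G^2$, the metric being independent of time. For merely smooth coefficients there are counterexamples across a cylinder; see Lascar-Zuily \cite{LZ} and Takase \cite{Takase}. In a nonlinear equation the coefficients depend on the solution, and their regularity in time is not known in advance. Indeed, Holmgren's theorem can fail for analytic nonlinear systems (M\'etivier \cite{Metivier}). Following Joly-Laurent \cite{JL}, Laurent-Loyola \cite{LL} showed that observability propagates analyticity in time for semi-linear waves. Loyola \cite{Loyola} obtained in this way unique continuation for semi-linear Schr\"odinger equations under the geometric control condition, for finite energy solutions in dimensions two and three. These works use that the nonlinearity is analytic and does not lose derivatives. We remove both restrictions. To our knowledge, no result of this kind was available for large solutions of quasi-linear equations or for Schr\"odinger maps.

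Let us also indicate the limits of our results. We treat smooth solutions and do not look for the minimal regularity. When the metric depends on $u$, the geometric hypothesis is a restriction on $u$, like the non-trapping hypothesis in the large data Cauchy theory of Kenig-Ponce-Vega \cite{KPV}. The potential in Theorem \ref{sharp} is not real.

Our starting point is the proof by Iandoli-Niu \cite{IN} of the controllability of \eqref{QNLS} for small data, which builds on the work of Zhu \cite{Zhu} on water waves. Their key observation is that, once the system is diagonalized, a wave of frequency $1/h$ reaches $\omega$ in a time of order $h$. During this time the metric created by the solution can be frozen, and a source term enters the observability inequality with a factor $h$. In \cite{IN} the low frequencies are then handled by smallness, which reduces unique continuation to the flat equation.

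We use the factor $h$ for another purpose. It says that, modulo the observation, the linearized operator gains one derivative in space, that is, half a derivative in time; see \eqref{sub}. Each such gain costs a factor $n$ when it is applied to $\partial_t^nu$. A full time derivative therefore costs $n^2$, and we obtain the following result.

\begin{theorem}{\bf (Propagation of Gevrey Regularity).}\label{gevrey}
Let $u$, $\omega$ and $t_0$ be as in Theorem \ref{main}. If $u\in G^2(I\times\omega)$, then $u\in G^2(I_1\times M)$ for some open interval $I_1\ni t_0$.
\end{theorem}

The class $G^2$ is exactly the one in which the series $\sum_n\partial_t^nu\,y^{2n}/(2n)!$ converges for small $y$. Its sum solves an elliptic equation in $(x,y)$, in which the time dependence of the coefficients appears as a Volterra operator of second order in $x$. This operator turns out to be small enough to be absorbed by a classical Carleman estimate, and Theorem \ref{main} follows. The same argument extends Lebeau's theorem to time dependent metrics.

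\begin{theorem}{\bf (Observability).}\label{obs}
Let $g(t)$ be a family of Riemannian metrics and $V$ a complex potential, both smooth on $[0,T]\times M$ and in $G^2((0,T)\times M)$. Suppose that $\omega$ satisfies the geometric control condition for $g(t_0)$, for some $t_0\in(0,T)$. Then there is $C>0$ such that every solution $v\in C([0,T];L^2(M))$ of $\ii\partial_tv+\Delta_{g(t)}v+Vv=0$ satisfies
\[
\|v(0)\|_{L^2(M)}^2\leq C\int_0^T\|v(t)\|^2_{L^2(\omega)}\,dt .
\]
\end{theorem}

Several of our tools are classical. Since the first order terms are large and not self-adjoint, we prove \eqref{sub} with an escape function, as in Doi \cite{Doi} and \cite{KPV}, rather than with defect measures. The passage from an a priori estimate to factorial bounds follows Morrey-Nirenberg \cite{MN} and Derridj-Zuily \cite{DZ}. Adding a variable to make an autonomous evolution equation elliptic goes back to Landis-Oleinik \cite{LO} and Lin \cite{Lin}. The gluing of Bessel modes in the proof of Theorem \ref{sharp} is due to Kumano-go \cite{Kumanogo} and Takase \cite{Takase}. What we add to it is the Gevrey estimate and a geometry in which the control condition holds.

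Section \ref{sec:hf} contains the high frequency estimate, and Section \ref{sec:gevrey} the proof of Theorem \ref{gevrey}. In Section \ref{sec:uc} we prove unique continuation for $G^2$ solutions of linear systems. Theorem \ref{main}, Corollary \ref{examples} and Theorem \ref{obs} are deduced in Section \ref{sec:nl}. Section \ref{sec:sharp} is devoted to Theorem \ref{sharp}.

\section{High frequency observability for the linear system}\label{sec:hf}
In this section we consider
\begin{equation}\label{lin}
L=\partial_t-\cL,\qquad \cL=\sum_{a,b}g^{ab}J\,X_aX_b+\sum_aB^aX_a+B^0,
\end{equation}
where $g^{ab}$ and $J$ are as in Definition \ref{gcc}, and $B^a$, $B^0$ are arbitrary smooth real matrices on $I\times M$.

\begin{proposition}\label{prop:sub}
Suppose that $\omega$ satisfies the geometric control condition for $p_{t_0}$. There are a compact interval $I_0=[t_0-\delta,t_0+\delta]\subset I$ and a real function $\chi\in C_c^\infty(\omega)$ such that, for every $s\in\R$,
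\begin{equation}\label{sub}
\|v\|_{L^2H^s}\leq C_s\big(\|Lv\|_{L^2H^{s-1}}+\|\chi v\|_{L^2H^s}+\|v\|_{L^2H^{s-1}}\big)
\end{equation}
for all $v\in C^\infty(I_0\times M;\R^N)$ which vanish at both ends of $I_0$. Here $L^2H^s=L^2(I_0;H^s(M))$.
\end{proposition}

The proof is given after two lemmas.

\subsection{Pseudo-differential calculus}
Fix a reference metric on $M$, and set $\Lambda=(1-\Delta)^{1/2}$ and $\|v\|_{H^s}=\|\Lambda^sv\|_{L^2}$. We denote by $\Psi^m$ the matrices of classical pseudo-differential operators of order $m$ depending smoothly on $t$. We use the usual symbolic calculus \cite{Taylor}. In particular, if $P$ and $Q$ are scalar with principal symbols $p$ and $q$, then $\ii[P,Q]$ has principal symbol $H_pq$, where $H_p$ is the Hamiltonian vector field of $p$. We also use G{\aa}rding's inequality: if $S\in\Psi^1$ is symmetric and its principal symbol is a positive definite matrix for $\xi\neq0$, then, locally uniformly in $t$,
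\begin{equation}\label{garding}
\langle SY,Y\rangle\geq c\|Y\|_{H^{1/2}}^2-C\|Y\|_{H^{-1/2}}^2 .
\end{equation}
Let $P=P(t)$ be a symmetric scalar differential operator with principal symbol $p_t$.

\subsection{Diagonalization}
The projectors $\Pi_\pm=\frac12(\mathrm{Id}\mp\ii J)$ satisfy
\begin{equation}\label{proj}
\Pi_++\Pi_-=\mathrm{Id},\qquad \Pi_\pm J=\pm\ii\Pi_\pm,\qquad\Pi_-=\overline{\Pi_+} .
\end{equation}

\begin{lemma}\label{diago}
Let $s\in\R$. There are operators $\Phi_\pm\in\Psi^{s-1/2}$ and $R_\pm\in\Psi^1$ such that, for every smooth $v$, the functions $Y_\pm=\Phi_\pm v$ solve
\begin{equation}\label{diag}
\partial_tY_\pm=\mp\ii PY_\pm+R_\pm Y_\pm+f_\pm .
\end{equation}
Moreover, locally uniformly in $t$,
\begin{align}
\|f_\pm\|_{H^{-1/2}}&\leq C\big(\|Lv\|_{H^{s-1}}+\|v\|_{H^{s-1}}\big),\label{diag1}\\
\|v\|_{H^s}&\leq C\big(\|Y_+\|_{H^{1/2}}+\|Y_-\|_{H^{1/2}}+\|v\|_{H^{s-1}}\big).\label{diag2}
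\end{align}
\end{lemma}
\begin{proof}
Set $W=(W_+,W_-)=\Lambda^{s-1/2}(\Pi_+v,\Pi_-v)$, so that $v=\Lambda^{1/2-s}(W_++W_-)$. By \eqref{proj}, the operator $\Pi_\pm\cL\pm\ii P\Pi_\pm$ has order one. So does $[\Lambda^{s-1/2},P]\Lambda^{1/2-s}$. Hence
\[
\partial_tW=-\ii EPW+RW+G,\qquad G=\Lambda^{s-1/2}(\Pi_+Lv,\Pi_-Lv),
\]
where $E=\mathrm{diag}(\mathrm{Id},-\mathrm{Id})$ and $R\in\Psi^1$.

Write $R=\mathrm{diag}(R_+,R_-)+R'$, with $R'$ block off-diagonal of principal symbol $r'$. Choose $K\in\Psi^{-1}$ with principal symbol $k=\frac{\ii}{2p_t}Er'$. Since $k$ anticommutes with $E$, the principal symbol of $\ii[EP,K]$ is $2\ii p_tEk=-r'$. Therefore $Y=(Y_+,Y_-)=(\mathrm{Id}+K)W$ solves
\[
\partial_tY=-\ii EPY+\mathrm{diag}(R_+,R_-)Y+R_0W+(\mathrm{Id}+K)G,\qquad R_0\in\Psi^0 .
\]
This gives \eqref{diag} and \eqref{diag1}. The identity $W=Y-KW$ gives \eqref{diag2}.
\end{proof}

\subsection{The frozen geodesic flow}
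\begin{lemma}\label{escape}
Suppose that $\omega$ satisfies the geometric control condition for $p_{t_0}$. There are $\delta>0$, a function $0\leq\psi\in C_c^\infty(\omega)$, and a real function $q\in C^\infty(T^*M\setminus0)$, homogeneous of degree zero, such that
\[
H_{p_t}q\geq\big(\tfrac12-\psi(x)\big)\,p_{t_0}^{1/2}\qquad\text{for }|t-t_0|\leq\delta .
\]
\end{lemma}
\begin{proof}
Let $\varphi_r$ be the flow of $H_{p_{t_0}}$ on the compact set $\Sigma=\{p_{t_0}=1\}$. By the geometric control condition and compactness, there are $r_0>0$ and $0\leq\psi\in C^\infty_c(\omega)$ such that $r_0^{-1}\int_0^{r_0}\psi\circ\varphi_r\,dr\geq1$ on $\Sigma$. Define on $\Sigma$
\[
q=\frac1{r_0}\int_0^{r_0}(r_0-r)\,\psi\circ\varphi_r\,dr,
\]
and extend $q$ by homogeneity. An integration by parts gives $H_{p_{t_0}}q\geq1-\psi$ on $\Sigma$. By continuity, $H_{p_t}q\geq\frac12-\psi$ on $\Sigma$ for $t$ close to $t_0$. The claim follows by homogeneity.
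\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sub}]
Take $\delta$, $\psi$ and $q$ from Lemma \ref{escape}, and choose $\chi\in C_c^\infty(\omega)$ equal to $1$ on the support of $\psi$. These do not depend on $s$. Let $Q_\pm$ be a symmetric, time independent, scalar operator with principal symbol $e^{\pm\beta q}$. By \eqref{diag},
\[
\frac{d}{dt}\langle Q_\pm Y_\pm,Y_\pm\rangle=\langle S_\pm Y_\pm,Y_\pm\rangle+2\,\mathrm{Re}\,\langle Q_\pm Y_\pm,f_\pm\rangle,
\]
where $S_\pm=\pm\ii[P,Q_\pm]+Q_\pm R_\pm+R_\pm^*Q_\pm$. If $r_\pm$ is the principal symbol of $R_\pm$, that of $S_\pm$ is
\[
e^{\pm\beta q}\big(\beta H_{p_t}q+r_\pm+r_\pm^*\big)\geq e^{\pm\beta q}\big(\tfrac\beta2-C_0-\beta\psi\big)p_{t_0}^{1/2},
\]
with $C_0$ independent of $\beta$. Fix $\beta>2C_0$. For $C_1$ large, \eqref{garding} applies to $S_\pm+C_1\chi\Lambda\chi$.

We integrate over $I_0$. There is no boundary term, because $Y_\pm$ vanishes at both ends. After Cauchy-Schwarz we get
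\[
\|Y_\pm\|_{L^2H^{1/2}}\leq C\big(\|f_\pm\|_{L^2H^{-1/2}}+\|\chi Y_\pm\|_{L^2H^{1/2}}+\|Y_\pm\|_{L^2H^{-1/2}}\big).
\]
Since $[\chi,\Phi_\pm]\in\Psi^{s-3/2}$, the last two terms are bounded by $C(\|\chi v\|_{L^2H^s}+\|v\|_{L^2H^{s-1}})$. We conclude by \eqref{diag1} and \eqref{diag2}.
\end{proof}

\subsection{Estimates in an algebra}
For the nonlinear problem we use the norms
\[
|v|_s:=\|v\|_{L^2H^s}+\|\partial_tv\|_{L^2H^s}.
\]
They satisfy $\sup_{I_0}\|v\|_{H^s}\leq C|v|_s$, and $|vw|_s\leq C|v|_s|w|_s$ when $s>d/2$.

\begin{corollary}\label{cor:alg}
Under the hypothesis of Proposition \ref{prop:sub}, every smooth $v$ satisfies
\begin{equation}\label{ell}
|v|_{s+2}\leq C_s\big(|\cL v|_s+|v|_s\big).
\end{equation}
If $v$ and $\partial_tv$ vanish at both ends of $I_0$, then
\begin{equation}\label{sub1}
|v|_s\leq C_s\big(|Lv|_{s-1}+|\chi v|_s+|v|_{s-1}\big).
\end{equation}
\end{corollary}
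\begin{proof}
The principal symbol $-p_tJ$ of $\cL$ is invertible, so $\|v\|_{H^{s+2}}\leq C(\|\cL v\|_{H^s}+\|v\|_{H^s})$ at each time. Applying this to $v$ and to $\partial_tv$, and using $\cL\partial_tv=\partial_t(\cL v)-(\partial_t\cL)v$, gives \eqref{ell}.

For \eqref{sub1}, apply \eqref{sub} to $v$ and to $\partial_tv$. We have $L\partial_tv=\partial_t(Lv)+(\partial_t\cL)v$. By ellipticity and $\cL v=\partial_tv-Lv$,
\[
\|(\partial_t\cL)v\|_{L^2H^{s-1}}\leq C\|v\|_{L^2H^{s+1}}\leq C\big(|v|_{s-1}+|Lv|_{s-1}\big).\qedhere
\]
\end{proof}

\section{Gevrey regularity for the nonlinear equation}\label{sec:gevrey}
In this section we prove Theorem \ref{gevrey}.

\subsection{The differentiated equations}
Set $Z=(t,u,Xu,(X_aX_bu)_{a,b})$ and write \eqref{NLS} as $\partial_tu=\cN(x,Z)$. We put $u_n=\partial_t^nu$ and $Z_n=\partial_t^nZ$. We denote by $D^k\cN$ the $k$-th differential in $Z$, evaluated along the solution. The linearized operator
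\[
\cL v=D\cN\big[(0,v,Xv,(X_aX_bv)_{a,b})\big]
\]
has the form \eqref{lin}. Let $I_0$ and $\chi$ be given by Proposition \ref{prop:sub}, and fix an integer $s>d/2$.

Since $\cN$ is of class $G^2$ and $Z$ is smooth, the chain rule bounds the $C^{s+1}(I_0\times M)$ norm of the coefficients of $D^k\cN$ by $C^k(k+s+1)!^2$. Hence, with a new constant $C$,
\begin{equation}\label{multi}
\big|D^k\cN[w_1,\dots,w_k]\big|_s\leq C^kk!^2\,|w_1|_s\cdots|w_k|_s,\qquad k\geq1 .
\end{equation}
Fa\`a di Bruno's formula reads
\begin{equation}\label{FdB}
u_{m+1}=\sum_{k=1}^m\frac{m!}{k!}\sum_{\substack{n_1+\dots+n_k=m\\ n_i\geq1}}D^k\cN\Big[\frac{Z_{n_1}}{n_1!},\dots,\frac{Z_{n_k}}{n_k!}\Big].
\end{equation}
Let $n\geq3$. We denote by $r_n$, respectively $\tilde r_n$, the sum of the terms of \eqref{FdB} with $m=n$, respectively $m=n+1$, in which all $n_i\leq n-1$. Then
\begin{equation}\label{eqn}
Lu_n=r_n,\qquad Lu_{n+1}=(n+1)D^2\cN[Z_1,Z_n]+\tilde r_n .
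\end{equation}

To localize in time we use powers of $\theta(t)=c\,(\delta^2-(t-t_0)^2)$, where $c>0$ is so small that $|\theta v|_\mu\leq|v|_\mu$ for all $v$ and $\mu$. We shall prove that, for suitable $A,B\geq1$,
\begin{equation}\label{ind}
|\theta^{2j-2}u_j|_{s+2}\leq B\,A^{(j-2)_+}(j-1)!^2\qquad\text{for all }j\geq1 .
\end{equation}
First we fix $B\geq1$ such that $|\theta^{2j-2}u_j|_{s+2}\leq B$ for $j=1,2,3$. From now on, constants may depend on $u$, $s$ and $B$, but not on $n$ or $A$. We set
\[
\cE_n:=A^{n-3}(n-1)!^2 .
\]

\begin{lemma}\label{rem}
There are $A_0$ and $C$ with the following property. If $A\geq A_0$, $n\geq3$, and \eqref{ind} holds for $j\leq n-1$, then
\[
|\theta^{2n-4}r_n|_s\leq C\,\cE_n/n,\qquad|\theta^{2n-2}\tilde r_n|_s\leq C\,\cE_n .
\]
\end{lemma}
\begin{proof}
Let $m\in\{n,n+1\}$, and consider a term of \eqref{FdB} with all $n_i\leq n-1$. Then $k\geq2$, so $\sum_i(2n_i-2)\leq2m-4$. By \eqref{multi} and \eqref{ind}, the $|\cdot|_s$ norm of this term multiplied by $\theta^{2m-4}$ is at most
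\begin{equation}\label{term}
m!\;C^kA^{e}\;k!\prod_i\frac{n_i!}{n_i^2},\qquad e:=\sum_i(n_i-2)_+ .
\end{equation}
We use three elementary inequalities:
\begin{equation}\label{comb}
k!\prod_in_i!\leq k^3(n-1)!,\qquad e\leq n-3-(k-4)_+,\qquad\sum_{n_1+\dots+n_k=m}\prod_in_i^{-2}\leq\frac{C^k}{m^2}.
\end{equation}

For the first one, suppose that $(m,k)\neq(n+1,2)$. Then $l=n-m+k-2$ is nonnegative and equals $k-2$ or $k-3$. Thus $k!\leq k^3\,l!$ and
\[
l!\prod_in_i!\leq l!\,(m-k+1)!\leq(n-1)!\,.
\]
If $(m,k)=(n+1,2)$, then $2\leq n_1,n_2\leq n-1$, so $n_1!\,n_2!\leq2(n-1)!$.

For the second one, if $k=2$ then $e\leq n-3$ by inspection. If $k\geq3$ then $e\leq(m-k-1)_+\leq(n-k)_+$, and we use $k\leq n+1$ and $n\geq3$.

The third one holds because some $n_i$ is at least $m/k$.

Summing \eqref{term} with the help of \eqref{comb}, we obtain the bound
\[
\frac{m!\,(n-1)!}{m^2}\,A^{n-3}\sum_{k\geq2}C^kA^{-(k-4)_+}.
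\]
The series is bounded uniformly for $A\geq2C$. Taking $m=n$ and $m=n+1$ gives the two estimates.
\end{proof}

\subsection{The iteration}
\begin{proof}[Proof of Theorem \ref{gevrey}]
We prove \eqref{ind} by induction. Let $n\geq4$, and suppose that it holds for $j\leq n-1$.

Since $u\in G^2(I\times\omega)$, there is $C_2$ such that $|\chi u_n|_{s+1}+|\chi u_{n+1}|_s\leq C_2^n\,n!^2$. We take $A\geq\max(A_0,2C_2)$. Then
\begin{equation}\label{st0}
|\chi u_n|_{s+1}+|\chi u_{n+1}|_s\leq C\,\cE_n/n .
\end{equation}
By \eqref{eqn} at rank $n-1$ we have $u_n=\cL u_{n-1}+r_{n-1}$. The induction hypothesis and Lemma \ref{rem} give
\begin{equation}\label{st1}
|\theta^{2n-4}u_n|_s\leq CA^{n-3}(n-2)!^2\leq C\,\cE_n/n^2 .
\end{equation}

We now gain two derivatives, one at a time. The function $v=\theta^{2n-3}u_n$ vanishes at the ends of $I_0$ together with $\partial_tv$, and
\[
Lv=\theta^{2n-3}r_n+(2n-3)\,\theta'\theta^{2n-4}u_n .
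\]
We apply \eqref{sub1} with $s+1$ in place of $s$. By Lemma \ref{rem}, \eqref{st0} and \eqref{st1},
\begin{equation}\label{st2}
|\theta^{2n-3}u_n|_{s+1}\leq C\,\cE_n/n .
\end{equation}
Since $u_{n+1}=\cL u_n+r_n$, this also gives
\begin{equation}\label{st3}
|\theta^{2n-3}u_{n+1}|_{s-1}\leq C\,\cE_n/n .
\end{equation}

Next take $v=\theta^{2n-2}u_{n+1}$. By \eqref{eqn},
\[
Lv=\theta^{2n-2}\tilde r_n+(n+1)\,\theta^{2n-2}D^2\cN[Z_1,Z_n]+(2n-2)\,\theta'\theta^{2n-3}u_{n+1}.
\]
The expression $D^2\cN[Z_1,Z_n]$ is a fixed second order differential operator in $x$, with smooth coefficients, applied to $u_n$. Hence $|Lv|_{s-1}\leq C\cE_n$, by Lemma \ref{rem}, \eqref{st2} and \eqref{st3}. Now \eqref{sub1}, \eqref{st0} and \eqref{st3} yield
\[
|\theta^{2n-2}u_{n+1}|_s\leq C\,\cE_n .
\]
Finally, we apply \eqref{ell} to $\theta^{2n-2}u_n$, using $\cL u_n=u_{n+1}-r_n$ and \eqref{st1}. We obtain
\[
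|\theta^{2n-2}u_n|_{s+2}\leq C_3\,A^{n-3}(n-1)!^2,
\]
with $C_3$ independent of $n$ and $A$. If $A\geq C_3$, this is \eqref{ind} for $j=n$.

On $I_1=(t_0-\delta/2,t_0+\delta/2)$ the function $\theta$ is bounded from below. Thus \eqref{ind} gives $\sup_{I_1}\|u_n\|_{H^{s+2}}\leq C_s^{n+1}n!^2$. The interval $I_1$ does not depend on $s$, so $u\in G^2(I_1\times M)$ by Sobolev embedding.
\end{proof}

\section{Unique continuation for the linear system}\label{sec:uc}
No geometric condition is needed in this section.

\begin{proposition}\label{prop:uc}
Let $L$ be as in \eqref{lin}, with $g^{ab}J$, $B^a$ and $B^0$ in $G^2(I\times M)$. Let $v\in G^2(I\times M;\R^N)$ solve $Lv=0$, and let $t_1\in I$. If all the functions $\partial_t^nv(t_1,\cdot)$, $n\geq0$, vanish on a nonempty open set, then they vanish on $M$.
\end{proposition}

We may assume that $t_1=0$, and we put $v_n=\partial_t^nv(0,\cdot)$. The proof is completed at the end of the section.

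\subsection{Reduction to an elliptic equation}
We work in a relatively compact part of a coordinate chart. There the system reads $\partial_tv=\sum_{|\alpha|\leq2}c_\alpha\partial_x^\alpha v$, and its second order part at $t=0$ is $J(x)\sum g^{jk}(x)\partial_j\partial_k$, with $(g^{jk})$ real, symmetric and positive definite. Since $n!^2\leq(2n)!$, there is $y_0>0$ such that the series
\[
U(x,y):=\sum_{n\geq0}v_n(x)\frac{y^{2n}}{(2n)!}
\]
converges in $C^2$ for $|y|\leq y_0$. Set $W=\Pi_+(0,x)U$. By \eqref{proj}, $U=W+\overline W$.

\begin{lemma}\label{transm}
Let $\cP=\partial_y^2-\ii\sum g^{jk}(x)\partial_j\partial_k$. If $y_0$ is small enough, then
\begin{equation}\label{volt}
|\cP W(x,y)|\leq C\sum_{|\alpha|\leq1}|\partial_x^\alpha W(x,y)|+C|y|\int_0^{|y|}\sum_{|\alpha|\leq2}|\partial_x^\alpha W(x,z)|\,dz .
\end{equation}
\end{lemma}
\begin{proof}
Put $c_{\alpha,j}=\partial_t^jc_\alpha(0,\cdot)$, so that $|c_{\alpha,j}|\leq C^{j+1}j!^2$. Leibniz' rule gives
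\[
v_{n+1}=\sum_\alpha\sum_{j+m=n}\frac{c_{\alpha,j}}{j!}\,\frac{(m+j)!}{m!}\,\partial_x^\alpha v_m .
\]
For $j\geq1$ and $m\geq0$ we have
\[
\frac{(m+j)!}{m!}\,\frac{y^{2m+2j}}{(2m+2j)!}=\frac y2\int_0^y\frac1{(j-1)!}\Big(\frac{y^2-z^2}4\Big)^{j-1}\frac{z^{2m}}{(2m)!}\,dz .
\]
Indeed, both sides equal $\mathcal I^j\big(y^{2m}/(2m)!\big)$, where $\mathcal If(y)=\frac y2\int_0^yf$. Multiplying the first identity by $y^{2n}/(2n)!$ and summing, we obtain
\[
\partial_y^2U=\sum_\alpha c_{\alpha,0}\,\partial_x^\alpha U+\frac y2\sum_\alpha\int_0^yK_\alpha(x,y,z)\,\partial_x^\alpha U(x,z)\,dz,
\]
where
\[
K_\alpha(x,y,z)=\sum_{j\geq1}\frac{c_{\alpha,j}(x)}{j!\,(j-1)!}\Big(\frac{y^2-z^2}4\Big)^{j-1}.
\]
For $y_0$ small all the series converge absolutely and $K_\alpha$ is bounded. We apply $\Pi_+(0,x)$, and use \eqref{proj} and the fact that $U$ is even in $y$. This gives \eqref{volt}.
\end{proof}

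\subsection{Carleman estimate}
We recall the local form of \cite[Theorem 8.3.1]{Hor63}.

\begin{theorem}\label{carleman}
Let $\cP$ be an elliptic operator of order two near $z_0\in\R^{d+1}$, with smooth complex coefficients and principal symbol $\pi(z,\zeta)$. Let $\phi$ be smooth and real, with $d\phi(z_0)\neq0$. Suppose that, at $z_0$,
\begin{equation}\label{pc}
\sum_{j,k}\partial_j\partial_k\phi\;\partial_{\zeta_j}\pi\,\overline{\partial_{\zeta_k}\pi}+\tau^{-1}\,\mathrm{Im}\sum_k\partial_{z_k}\pi\,\overline{\partial_{\zeta_k}\pi}>0
\end{equation}
whenever $\zeta=\Xi+\ii\tau\,d\phi(z_0)$, with $\Xi$ real and $\tau\in\R\setminus\{0\}$, and $\pi(z_0,\zeta)=0$. Then there is a neighborhood $\mathcal U$ of $z_0$ such that, for large $\tau$ and all $w\in C^2_c(\mathcal U)$,
\begin{equation}\label{carl}
\sum_{|\alpha|\leq2}\tau^{\frac32-|\alpha|}\|e^{\tau\phi}\partial^\alpha w\|_{L^2}\leq C\|e^{\tau\phi}\cP w\|_{L^2}.
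\end{equation}
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:uc}]
Let $\mathcal Z$ be the interior of the set where all the $v_n$ vanish, and suppose that $\emptyset\neq\mathcal Z\neq M$. Since $M$ is connected, in some chart there is a ball $B(x_c,\varrho)\subset\mathcal Z$ whose closure meets $M\setminus\mathcal Z$ at exactly one point $x_0$. Put
\[
z_0=(x_0,0),\qquad\psi(x,y)=\varrho^2-|x-x_c|^2-y^2,\qquad\phi=e^{\beta\psi}.
\]
On the support of $W$ we have $\psi\leq0$, and equality is possible only at $z_0$. Also $d\psi(z_0)=(\nu,0)$ with $\nu\neq0$.

We check \eqref{pc}. The symbol of $\cP$ is $\pi=-\eta^2+\ii g(\xi,\xi)$, which is elliptic. Write $\zeta=(\xi,\eta)+\ii\tau'(\nu,0)$, with $\tau'=\beta\tau$. By homogeneity we may restrict to the compact set where $|\zeta|=1$ and $\pi(z_0,\zeta)=0$, which does not depend on $\beta$. On this set $|\tau'|$ is bounded from below, by ellipticity. The left side of \eqref{pc} equals
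\[
\beta^2\big|2g(\xi+\ii\tau'\nu,\nu)\big|^2+O(\beta),
\]
and $|g(\xi+\ii\tau'\nu,\nu)|\geq|\tau'|\,g(\nu,\nu)$. So \eqref{pc} holds for $\beta$ large. We fix such a $\beta$. We take $\mathcal U$ of the form $\mathcal V\times(-y_1,y_1)$, with $y_1<y_0$, and write $\|f\|_\tau=\|e^{\tau\phi}f\|_{L^2(\mathcal U)}$.

In $\mathcal U$ we have $\phi(x,z)-\phi(x,y)\geq c(y^2-z^2)$ for $0\leq z\leq|y|$. Moreover, for $y,z\geq0$,
\[
\int_0^yy\,e^{-c\tau(y^2-z^2)}\,dz\leq\frac1{c\tau},\qquad\int_z^\infty y\,e^{-c\tau(y^2-z^2)}\,dy=\frac1{2c\tau}.
\]
By Schur's test,
\begin{equation}\label{schur}
\Big\|\,|y|\int_0^{|y|}|f(x,z)|\,dz\Big\|_\tau\leq\frac C\tau\,\|f\|_\tau .
\end{equation}

Let $w=\kappa W$, where $\kappa\in C_c^\infty(\mathcal U)$ equals $1$ near $z_0$. There is $\epsilon>0$ such that $\phi\leq1-\epsilon$ on the support of $W-w$ in $\overline{\mathcal U}$. Thus \eqref{volt} and \eqref{schur} give
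\[
\|\cP w\|_\tau\leq C\sum_{|\alpha|\leq1}\|\partial^\alpha w\|_\tau+\frac C\tau\sum_{|\alpha|\leq2}\|\partial^\alpha w\|_\tau+Ce^{(1-\epsilon)\tau}.
\]
We apply \eqref{carl} to each component of $w$. On its left side the second derivatives carry the factor $\tau^{-1/2}$, which is larger than $C/\tau$. So both sums are absorbed for large $\tau$, and $\|w\|_\tau\leq Ce^{(1-\epsilon)\tau}$.

Letting $\tau\to\infty$, we find that $w=0$ where $\phi>1-\epsilon$. Hence $U$ vanishes near $z_0$, and all the $v_n$ vanish on a common neighborhood of $x_0$. This contradicts $x_0\notin\mathcal Z$.
\end{proof}

\section{Nonlinear unique continuation and observability}\label{sec:nl}
\subsection{Nonlinear unique continuation}
We use the standard fact that $G^2$ is stable under differentiation, products, and composition with functions of class $G^2$.

\begin{proof}[Proof of Theorem \ref{main}]
In both cases $u\in G^2(I\times\omega)$. By Theorem \ref{gevrey}, $u\in G^2(I_1\times M)$.

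In case (1), set $v=u-\tilde u$, $z=(u,Xu)$ and $\tilde z=(\tilde u,X\tilde u)$. Omitting $(t,x)$, we have
\[
\partial_tv=\sum_{a,b}A^{ab}(z)X_aX_bv+\sum_{a,b}\big(A^{ab}(z)-A^{ab}(\tilde z)\big)X_aX_b\tilde u+F(z)-F(\tilde z).
\]
By Taylor's formula with integral remainder, the terms after the first sum form a linear expression in $(v,Xv)$ with coefficients in $G^2(I_1\times M)$. So $Lv=0$ for an operator $L$ as in Proposition \ref{prop:uc}.

In case (2), the function $v=\partial_tu$ solves the linearized equation, which is again of this form.

In both cases $v$ vanishes on $I_1\times\omega$. We conclude by applying Proposition \ref{prop:uc} at each $t_1\in I_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(1) Identify $\C$ with $\R^2$, and set $a=h_1'(|u|^2)^2|u|^2$ and $b=h_1'(|u|^2)^2u^2$. Then \eqref{QNLS} reads $\partial_tu=\mathsf A\Delta u+F(u,\nabla u)$, where $\mathsf Aw=\ii\big((1+a)w+b\bar w\big)$, and $\mathsf A$ and $F$ are polynomial. We have
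\[
\mathsf A^2=-\big((1+a)^2-|b|^2\big)\mathrm{Id}=-\lambda^2\,\mathrm{Id},\qquad\lambda=\sqrt{1+2a}.
\]
The equation is therefore of Schr\"odinger type, with $J=\mathsf A/\lambda$ and $p_t=\lambda|\xi|^2$. Theorem \ref{main} with $\tilde u=0$ gives $u(t_0)=0$. The $L^2$ norm is conserved, so $u\equiv0$.

(2) Take for $J$ the multiplication by $\ii$, and $\tilde u=0$.

(3) View $\mathbb S^2$ as the set of unit imaginary quaternions in $\mathbb H=\R^4$. Since $u\cdot\Delta u=-|\nabla u|^2$, the equation reads $\partial_tu=u\,\Delta u-|\nabla u|^2$, with the quaternionic product. This has the form \eqref{NLS}, with coefficients polynomial in $(u,Xu)$. It is of Schr\"odinger type along $u$, with $J$ the left multiplication by $u$ and $p_t=|\xi|^2$. Theorem \ref{main} gives $\partial_tu=0$, hence $u\times\Delta u=0$.
\end{proof}

\subsection{Strong observability}
\begin{proof}[Proof of Theorem \ref{obs}]
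The equation has the form $Lv=0$, with $L$ as in \eqref{lin}. Its Cauchy problem is well posed in every $H^s$, in both directions of time, by the usual estimate for the energy $\|(1-\Delta_{g(t)})^{s/2}v\|_{L^2(d\mathrm{vol}_{g(t)})}$.

Let $\vartheta\not\equiv0$ be a smooth function of $t$, compactly supported in the interior of $I_0$. Applying \eqref{sub} with $s=0$ to $\vartheta v$, first for smooth data and then by density, we get
\begin{equation}\label{weak}
\|v(0)\|_{L^2}\leq C\big(\|v\|_{L^2((0,T)\times\omega)}+\|v(0)\|_{H^{-1}}\big).
\end{equation}
Suppose that the theorem is false. Then there are solutions $v^k$ with $\|v^k(0)\|_{L^2}=1$ which tend to $0$ in $L^2((0,T)\times\omega)$. A subsequence of $v^k(0)$ converges weakly in $L^2$ and strongly in $H^{-1}$. By \eqref{weak} its limit is not zero. The corresponding solution $v$ vanishes on $(0,T)\times\omega$.

We show that $v$ is smooth in the interior of $I_0$. Suppose that $v\in L^2_{loc}H^s$ there, which is true for $s=0$. Let $\delta_h$ be the difference quotient in time. The functions $\delta_hv$ and $L\delta_hv=(\delta_h\cL)\,v(\cdot+h)$ are bounded in $L^2_{loc}H^{s-2}$, and $\chi\delta_hv=0$. By mollification, \eqref{sub} with $s-1$ in place of $s$ applies to $\vartheta\,\delta_hv$, for any $\vartheta$ as above. Letting $h\to0$ gives $\cL v=\partial_tv\in L^2_{loc}H^{s-1}$. By ellipticity, $v\in L^2_{loc}H^{s+1}$. By induction and the equation, $v$ is smooth.

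Theorem \ref{main} with $\tilde u=0$ now gives $v(t_0)=0$. Hence $v(0)=0$, a contradiction.
\end{proof}

\section{Optimality of the Gevrey exponent}\label{sec:sharp}
In this section we prove Theorem \ref{sharp}. It rests on the following construction near a disc, in polar coordinates $(r,\vartheta)$.

\begin{proposition}\label{disc}
Let $R,\epsilon>0$ and $\sigma>2$. There are $u\in C^\infty(\R\times\R^2)$ and $V\in G^\sigma(\R\times\R^2)$, $2\pi$-periodic in time, such that $\ii\partial_tu+\Delta u+Vu=0$, with $u=V=0$ for $r\leq R$, and $u=1$, $V=0$ for $r\geq R+\epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\omega\subset\T^2$ be the union of the open disc of radius $5/2$ centered at $(0,0)$ and the open disc of radius $1$ centered at $(\pi,\pi)$. These discs remain embedded and disjoint when their radii are increased by $1/5$. Apply Proposition \ref{disc} with $\epsilon=1/10$ around each of them, and set $u=1$, $V=0$ elsewhere.

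It remains to check the geometric control condition. A geodesic with irrational slope is dense. The lifts of a closed geodesic with primitive direction $(p,q)\in\mathbb Z^2$ are parallel lines at distance $2\pi/\sqrt{p^2+q^2}$ from each other. If $p^2+q^2\geq2$, this distance is at most $\sqrt2\,\pi<5$, so the geodesic meets the first disc. A horizontal or vertical geodesic meets one of the two discs, because $5/2+1>\pi$.
\end{proof}

\subsection{The modes}
Fix an integer $a\geq4$ such that $2a/(a-3)\leq\sigma$. In what follows $n\geq n_0$, with $n_0$ large, and constants do not depend on $n$. Set
\[
r_n=R+\frac1n,\qquad k_n=n^a,\qquad\kappa_n^2=k_n^2-\frac14,\qquad\tau_n=\lfloor\kappa_n^2r_n^{-2}\rfloor,\qquad Q_n(r)=\kappa_n^2r^{-2}-\tau_n .
\]
On $[r_{n+2},r_n]$ we have $0\leq Q_n\leq Cn^{2a-2}$. Let $y_n$ be a solution of $y_n''=Q_ny_n$ on this interval, with $y_n(r_{n+2})>0$ and $y_n'(r_{n+2})=0$. Then $y_n>0$, and
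\[
u_n=r^{-1/2}\,y_n(r)\,e^{\ii(k_n\vartheta-\tau_nt)}
\]
solves the free Schr\"odinger equation. The function $m_n=y_n'/y_n$ satisfies $m_n'=Q_n-m_n^2$, so
\begin{equation}\label{ricc}
0\leq m_n\leq(\max Q_n)^{1/2}\leq Cn^{a-1}.
\end{equation}
By the same equation, each derivative of $m_n$ is bounded by a power of $n$.

The modes $u_n$ and $u_{n+1}$ are both defined on $[r_{n+2},r_{n+1}]$. We write this interval as $[\rho_n-4\ell_n,\rho_n+4\ell_n]$, so that $\ell_n$ is of order $n^{-2}$.

\begin{lemma}\label{gap}
There is $c_1>0$ such that $m_n-m_{n+1}\geq c_1n^{a-1}$ on $[\rho_n-2\ell_n,\rho_n+4\ell_n]$.
\end{lemma}
\begin{proof}
On $[r_{n+2},r_{n+1}]$,
\[
Q_n-Q_{n+1}=\kappa_n^2(r_{n+1}^{-2}-r_n^{-2})-(\kappa_{n+1}^2-\kappa_n^2)(r^{-2}-r_{n+1}^{-2})+O(1)\geq cn^{2a-2},
\]
since the second term is $O(n^{2a-3})$. The function $D=m_n-m_{n+1}$ solves
\[
D'=Q_n-Q_{n+1}-(m_n+m_{n+1})D .
\]
By \eqref{ricc}, if $c_1$ is small, then $D'\geq\frac c2n^{2a-2}$ wherever $D\leq c_1n^{a-1}$. Also $D(r_{n+2})\geq-Cn^{a-1}$. Hence $D$ reaches $c_1n^{a-1}$ within a distance $Cn^{1-a}$ of $r_{n+2}$, and it stays above this value. Since $a\geq4$, this distance is less than $2\ell_n$ for large $n$.
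\end{proof}

We normalize the $y_n$ successively by $y_{n+1}(\rho_n)=y_n(\rho_n)$. By Lemma \ref{gap}, with $\Gamma_n=cn^{a-3}$ for some $c>0$,
\begin{equation}\label{ratio}
\frac{y_n}{y_{n+1}}\leq e^{-\Gamma_n}\ \text{ on }[\rho_n-2\ell_n,\rho_n-\ell_n],\qquad\frac{y_{n+1}}{y_n}\leq e^{-\Gamma_n}\ \text{ on }[\rho_n+\ell_n,\rho_n+2\ell_n].
\end{equation}
Lemma \ref{gap} and $m_n,m_{n+1}\geq0$ also give $y_{n+1}(\rho_n)=y_n(\rho_n)\leq e^{-\Gamma_n}y_n(\rho_{n-1})$. Iterating this and using \eqref{ricc}, we obtain
\begin{equation}\label{small}
y_n\leq Ce^{-cn^{a-2}}\qquad\text{on }[r_{n+2},r_n].
\end{equation}

\subsection{Gluing}
\begin{proof}[Proof of Proposition \ref{disc}]
Choose cut-off functions $0\leq\chi_n(r)\leq1$, equal to $1$ on $[\rho_n-\ell_n,\rho_{n-1}+\ell_{n-1}]$, supported in $(\rho_n-2\ell_n,\rho_{n-1}+2\ell_{n-1})$, and such that $|\chi_n^{(j)}|\leq C_jn^{2j}$. Put $r_*=\rho_{n_0-1}$, and take $n_0$ so large that $r_{n_0}<R+\epsilon/2$.

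For $r\leq r_*+\ell_{n_0-1}$ define
\[
u=\sum_{n\geq n_0}\chi_nu_n .
\]
At most two terms are nonzero at each point. By \eqref{small}, $u$ is smooth, and it vanishes for $r\leq R$. It solves the free equation outside the intervals listed in \eqref{ratio}. We set $V=0$ outside these intervals, and $V=-(\ii\partial_tu+\Delta u)/u$ on them.

On each of these intervals, the larger mode is not cut off and the smaller one is multiplied by a cut-off $\chi$. Denote their radial factors by $y_+$ and $y_-$. A direct computation gives
\[
V=-\frac{\alpha(r)e^{\ii\Theta}}{1+\gamma(r)e^{\ii\Theta}},\qquad\alpha=\frac{\chi''y_-+2\chi'y_-'}{y_+},\qquad\gamma=\frac{\chi y_-}{y_+},
\]
where $\Theta=\pm\big((k_{n+1}-k_n)\vartheta-(\tau_{n+1}-\tau_n)t\big)$. By \eqref{ratio}, $|\gamma|\leq e^{-\Gamma_n}$, and every derivative of $\alpha$ and $\gamma$ is bounded by $e^{-\Gamma_n}$ times a power of $n$.

Since $|\tau_{n+1}-\tau_n|\leq Cn^{2a}$, we have $|e^{\ii\Theta}|\leq e^{\Gamma_n/2}$ in a strip $|\mathrm{Im}\,t|\leq c\,n^{-a-3}$. In this strip each spatial derivative $\partial_x^\mu V$ is holomorphic in $t$ and bounded by $C_\mu e^{-\Gamma_n/4}$. Cauchy's inequalities give, for real $t$,
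\[
|\partial_t^j\partial_x^\mu V|\leq C_\mu\,j!\,(Cn^{a+3})^j\,e^{-cn^{a-3}}\leq C_\mu^{\,j+1}\,j!^{\,1+\frac{a+3}{a-3}},
\]
with a new constant $C_\mu$ in the last expression. The first bound shows that $V$ is smooth and flat at $r=R$. The second one shows that $V\in G^\sigma$, because $1+\frac{a+3}{a-3}=\frac{2a}{a-3}\leq\sigma$.

It remains to connect $u$ to the constant $1$. Near $r_*$ we have $u=f(r)e^{\ii(k\vartheta-\tau t)}$, with $f>0$ and integers $k,\tau$. Let $h(r)=f(r_*)+b\log(r/r_*)$, with $b>r_*f'(r_*)$. This is a stationary solution of the free equation. For small $\eta<\ell_{n_0-1}/2$,
\[
0<h<f\ \text{ on }[r_*-2\eta,r_*),\qquad h>f\ \text{ on }(r_*,r_*+2\eta].
\]
Let $\tilde f$ be the product of $f$ with a cut-off with values in $[0,1]$, equal to $1$ for $r\leq r_*+\eta$ and to $0$ for $r\geq r_*+2\eta$. Let $\tilde h$ be a smooth function of $r$ which vanishes for $r\leq r_*-2\eta$, lies between $0$ and $h$ on $[r_*-2\eta,r_*-\eta]$, equals $h$ on $[r_*-\eta,r_*+2\eta]$, is positive beyond, and equals $1$ for $r\geq R+\epsilon$.

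For $r\geq r_*-2\eta$ we redefine $u=\tilde f\,e^{\ii(k\vartheta-\tau t)}+\tilde h$. This function solves the free equation for $|r-r_*|\leq\eta$, and there we set $V=0$. On the rest of the region $r\geq r_*-2\eta$, the quantity $|\tilde f-\tilde h|$ is bounded from below. There $V=-(\ii\partial_tu+\Delta u)/u$ is smooth, and holomorphic in $t$ in a fixed strip. It vanishes for $r\geq R+\epsilon$. All the time frequencies are integers, so $u$ and $V$ are $2\pi$-periodic in time.
\end{proof}

\end{document}
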